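\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Non-contractible Reeb orbits]{Non-contractible Reeb orbits
and the Hofer--Zehnder problem for Liouville domains
with vanishing symplectic homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on the boundary of a Liouville domain with vanishing symplectic homology
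and residually finite fundamental group,
one homologically visible closed Reeb orbit that is non-contractible in the domain
forces infinitely many simple closed orbits.
We assume no convexity, index or non-degeneracy condition,
and the class of the orbit may have finite order.
We also bound from below the growth of the number of orbits,
and obtain $\mathcal{C}^0$-open and dense sets of contact forms
with infinitely many simple closed orbits.
\end{abstract}

\maketitle

\section{Introduction}

Let $(W,\lambda)$ be a connected Liouville domain of dimension $2n\geq 4$,
and consider the Reeb flow of the contact form $\alpha=\lambda|_{\partial W}$.
A closed orbit $x$ has a period $T(x)$ and iterates $x^l$, $l\geq 1$.
It is said to be simple if it is not an iterate of a shorter orbit.
We denote by $\Spec(\alpha)$ the set of all periods,
and by $\NN(T)$ the number of simple closed orbits of period at most $T$.
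We say that a closed orbit $x$ is \emph{visible}
if it is isolated and its local symplectic homology $\SH(x;\Q)$ is non-zero.
For instance, a simple orbit is visible if it is non-degenerate,
or more generally if it is isolated and its return map has non-zero fixed point index.

By a theorem of Franks \cite{Fr},
a Hamiltonian diffeomorphism of $\mathbb{S}^2$ with more than two fixed points
has infinitely many periodic points.
Hofer and Zehnder \cite{HZ} conjectured a generalization to higher dimensions.
G\"urel \cite{Gu} proposed to read their conjecture as a general principle:
a periodic orbit that is not required by Floer homology,
such as a non-contractible one,
should force infinitely many others.
For Hamiltonian diffeomorphisms,
a homological form of the conjecture was proved by Shelukhin \cite{Sh}
on monotone manifolds with semisimple quantum homology,
and non-contractible orbits are treated in \cite{Gu, GG2, Su}.

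For Reeb flows the question is well understood in dimension three (see \cite{CGHHL}).
In higher dimensions the closest results that we know are the following.
\c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM} proved
that a hyperbolic orbit on the standard sphere forces infinitely many simple closed orbits,
assuming a lower bound on the indices of all closed orbits.
\c{C}ineli, Ginzburg and G\"urel \cite{CGG1, CGG2} proved
that a non-degenerate dynamically convex Reeb flow on $\mathbb{S}^{2n-1}$
has either $n$ or infinitely many simple closed orbits
if it is centrally symmetric or if $n=3$.
All these results impose conditions on every closed orbit of the flow.
Fernandes and Pering \cite{FP} obtained, when $c_1(W)=0$,
that $\NN(T)$ grows at least like $T/\log T$ from a condition on just one orbit,
namely that it is a symplectically degenerate maximum
whose homology class has infinite order.

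In this article we establish the principle for non-contractible orbits
when the symplectic homology $\SH(W;\Z)$ vanishes.
Recall that this is the case for subcritical and flexible Weinstein domains \cite{Ci, MS},
and for the product of any Liouville domain with a disc \cite{Oa}.
For Weinstein domains with $n\geq 3$ the inclusion of the boundary
induces an isomorphism of fundamental groups,
and every finitely presented group occurs already in the subcritical case.

Before stating our main result we need one more definition.
For a free homotopy class $g$ of loops in $W$
we denote by $g^l$ the class of the $l$-th iterates.
We say that $g$ is \emph{tame} if there are a prime $p$ and an integer $N\geq 1$ such that
\begin{equation}\label{eq: tame}
g^{l}\neq g^{pi}\qquad\text{for all } i,l\geq 1 \text{ with } l\equiv 1 \bmod N\,.
\end{equation}
This holds in each of the following cases.
\begin{itemize}
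\item Some homomorphism from $\pi_1(W)$ to a group sends $g$
to the conjugacy class of an element of finite order $N>1$.
Indeed, if $p$ divides $N$ then the image of $g^l$ has order $N$,
while that of $g^{pi}$ has smaller order.
\item The classes $g^l$, $l\geq 1$, are pairwise distinct.
Here we can take $N=p=2$.
\end{itemize}
Thus every non-trivial class of finite order is tame,
and \emph{every} non-trivial class is tame
if $\pi_1(W)$ is residually finite or word hyperbolic.

\begin{thm}[Non-contractible orbits]\label{thm: main}
Let $W$ be a Liouville domain with $\SH(W;\Z)=0$.
Suppose that the Reeb flow on $\partial W$ has a visible closed orbit
whose free homotopy class in $W$ is tame.
Then it has infinitely many simple closed orbits.
More precisely,
$$
\sum_{y \text{ simple}}\frac{1}{T(y)}=\infty\,.
$$
\end{thm}

In particular,
if $\SH(W;\Z)=0$ and $\pi_1(W)$ is residually finite
then all the non-degenerate closed orbits of a Reeb flow on $\partial W$
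with finitely many simple closed orbits are contractible in $W$.

Following Shelukhin \cite{Sh},
we compare the Smith inequality of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ}
with a uniform bound on the length of bars.
This strategy was brought to Reeb flows in \cite{CGG1}.
If there are finitely many simple closed orbits
then the dimension $d(t)$ of the filtered symplectic homology over $\F_p$ is bounded,
while the Smith inequality says that $d(pt)\geq d(t)$.
These two facts are compatible,
and in \cite{CGG1} dynamical convexity is used to go further.
We use instead that a homotopy class can have several $p$-th roots.
Suppose for example that $\pi_1(W)=\{e,g\}$.
Both classes have trivial square,
and so, keeping track of classes, the Smith inequality for $p=2$ becomes
$$
d_e(2t)\geq d_e(t)+d_g(t)\,.
$$
The non-contractible homology at all dyadic scales
therefore accumulates in the contractible class.
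The odd iterates of one visible orbit provide enough of it
to make $d_e$ unbounded.

\begin{rmk}
The hypothesis on $\SH(W;\Z)$ cannot be dropped.
Katok's Finsler metrics descend to real projective spaces \cite{Zi},
where they have finitely many prime closed geodesics,
some of which are non-degenerate and non-contractible.
\end{rmk}

\begin{rmk}
Theorem \ref{thm: main} does not say that the new orbits are non-contractible.
It also leaves out the non-trivial classes that are not tame.
Such a class has infinite order,
is trivial in every finite quotient of $\pi_1(W)$,
and satisfies $g^i=g^j$ for some $i>j\geq 1$.
Finally, we do not decide whether
the boundary of a non-simply connected domain with vanishing symplectic homology
can carry a Reeb flow with finitely many simple closed orbits, all contractible.
\end{rmk}

When the iterates of the class are distinct,
a more direct adaptation of the arguments of \cite{Sh, Su}
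gives explicit growth rates.

\begin{thm}[Growth]\label{thm: growth}
Suppose that $\SH(W;\Z)=0$,
and that the Reeb flow on $\partial W$ has a visible closed orbit in a class $g$.
\begin{enumerate}
\item If the classes $g^l$, $l\geq 1$, are pairwise distinct
then $\liminf_{T\to\infty}\NN(T)/T>0$.
\item If $g$ has infinite order in $H_1(W;\Z)$
then $\liminf_{T\to\infty}\NN(T)\log T/T^2>0$.
\end{enumerate}
\end{thm}

Since Theorem \ref{thm: main} allows degenerate and iterated orbits,
its conclusion is stable under perturbations
that give no control on the Reeb vector field.
We endow the set of contact forms $f\alpha$, for $f$ smooth and positive,
with the topology of uniform convergence of $f$.

\begin{cor}[$\mathcal{C}^0$-open and dense sets]\label{cor: open dense}
Suppose that $\SH(W;\Z)=0$,
and that some loop in $\partial W$ represents a tame class in $W$.
Then the contact forms $f\alpha$ with infinitely many simple closed orbits
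contain a $\mathcal{C}^0$-open and $\mathcal{C}^0$-dense set.
\end{cor}

In Section \ref{sec: SH} we collect the properties of filtered symplectic homology that we need,
and derive two refinements of the Smith inequality.
In Section \ref{sec: local} we show that visibility
persists along an arithmetic progression of iterates.
Theorem \ref{thm: main} is proved in Section \ref{sec: main},
Theorem \ref{thm: growth} in Section \ref{sec: growth},
and Corollary \ref{cor: open dense} in Section \ref{sec: C0}.

\section{Filtered symplectic homology}\label{sec: SH}

We refer to \cite[Section 2]{CGG1}, \cite{Mc} and \cite{Ri}
for the constructions recalled in this section.
No global grading is used,
so we make no assumption on $c_1(W)$.
We say that $\alpha$ is \emph{locally finite} if $\NN(T)$ is finite for every $T$.
In this case all closed orbits are isolated,
and $\Spec(\alpha)$ meets every bounded interval in a finite set.
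Theorems \ref{thm: main} and \ref{thm: growth} are trivial
if $\alpha$ is not locally finite.
We thus assume local finiteness until the end of Section \ref{sec: growth}.

Let $\widehat{W}=W\cup\big(\partial W\times[1,\infty)\big)$ be the completion of $W$,
with radial coordinate $r$.
For a positive $t\notin\Spec(\alpha)$ and a coefficient ring $\F$,
the group $\SH^t(\F)$ is the Floer homology of a Hamiltonian on $\widehat{W}$ of slope $t$,
i.e.\ equal to $tr$ plus a constant outside a compact set.
There are continuation maps $\SH^s(\F)\to\SH^t(\F)$ for $s\leq t$,
and $\SH(W;\F)$ is the direct limit.
These groups and maps split according to the free homotopy classes of loops in $W$:
$$
\SH^t(\F)=\bigoplus_c \SH^t_c(\F)\,.
$$
If $c$ is non-trivial then $\SH^t_c(\F)=0$ for small $t$.

We can compute $\SH^t(\F)$ with a small perturbation of a radial Hamiltonian $h(r)$
that vanishes on $W$ and is strictly convex until its slope reaches $t$.
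A closed Reeb orbit $x$ with $T(x)<t$ gives a circle of $1$-periodic orbits of $h$,
whose action is a strictly increasing function of $T(x)$.
The local symplectic homology $\SH(x;\F)$ is the local Floer homology of this circle.
Both $\SH^t_c(\F)$ and $\SH(x;\F)$ are computed by finitely generated free complexes over $\Z$.
Hence if one of them is non-zero over $\Q$ then it is non-zero over every field.
If $s$ and $t$ are not periods and $T$ is the only period between them,
there is an exact triangle
\begin{equation}\label{eq: triangle}
\SH^s_c(\F)\longrightarrow \SH^t_c(\F)\longrightarrow
\bigoplus_{[x]=c,\; T(x)=T}\SH(x;\F)\longrightarrow \SH^s_c(\F)\,.
\end{equation}
The continuation map $\SH^s_c(\F)\to\SH^t_c(\F)$ is an isomorphism
whenever no orbit in the class $c$ has period in $[s,t]$.

The following bound is well known (cf.\ \cite{GS}).
We recall the argument in order to make clear
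that it applies to all classes and all fields.

\begin{lemma}\label{lemma: bars}
If $\SH(W;\Z)=0$ then there is $C>0$ such that, for every field $\F$,
the continuation map $\SH^s(\F)\to\SH^t(\F)$ vanishes whenever $t\geq s+C$.
\end{lemma}

\begin{proof}
The unit vanishes in the direct limit,
and so it vanishes in $\SH^C(\Z)$ for some $C\notin\Spec(\alpha)$.
It then vanishes in $\SH^C(\F)$ for every $\F$.
For $t\geq s+C$, the continuation map is obtained
by inserting the unit in the second factor
of the pair-of-pants product $\SH^s(\F)\otimes\SH^C(\F)\to\SH^t(\F)$ \cite{Ri}.
\end{proof}

We now turn to the Smith inequality.

\begin{prop}\label{prop: Smith}
Let $p$ be a prime.
\begin{enumerate}
\item\label{Smith classes} \emph{Homotopy classes}:
for every class $c'$ and every $t>0$ with $pt\notin\Spec(\alpha)$ we have
$$
\dim\SH^{pt}_{c'}(\F_p)\geq\sum_{c\,:\;c^p=c'}\dim\SH^t_c(\F_p)\,.
$$
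\item\label{Smith local} \emph{Single orbits}:
for every closed orbit $x$ we have $\dim\SH(x^p;\F_p)\geq\dim\SH(x;\F_p)$.
\end{enumerate}
\end{prop}

Note that $pt\notin\Spec(\alpha)$ implies $t\notin\Spec(\alpha)$.
Before proving the proposition we recall the localization theorem,
due to Seidel \cite{Se} for $p=2$
and to Shelukhin and Zhao \cite{SZ} for all primes and in filtered form.
Let $H$ be a $1$-periodic Hamiltonian of slope $t$
whose iterate $H^{(p)}(s,z)=pH(ps,z)$ is non-degenerate,
and let $\K=\F_p((u))$.
The Tate complex of $H^{(p)}$ is $\CF(H^{(p)};\F_p)\otimes\K^2$.
Its differential deforms the Floer differential
by terms that count Floer cylinders of $H^{(p)}$
for families of almost complex structures,
composed with rotations of loops by multiples of $1/p$.
It is filtered by the action,
and we denote its homology by $\widehat{\HF}$.
The localization theorem gives isomorphisms
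\begin{equation}\label{eq: localization}
\widehat{\HF}{}^{(pa,pb)}(H^{(p)})\cong\HF^{(a,b)}(H;\F_p)\otimes\K^2
\end{equation}
for all $-\infty\leq a<b\leq\infty$ such that $pa$ and $pb$ are not actions of $H^{(p)}$.
They commute with the maps that increase $b$.
Moreover, the spectral sequence of the filtration by the equivariant parameters shows that
\begin{equation}\label{eq: Tate bound}
\dim_{\K}\widehat{\HF}{}^{(pa,pb)}(H^{(p)})\leq 2\dim\HF^{(pa,pb)}(H^{(p)};\F_p)\,.
\end{equation}
This last argument is algebraic,
and applies separately to each direct summand of the Tate complex
that is spanned by a rotation invariant set of orbits.

\begin{proof}[Proof of Proposition \ref{prop: Smith}]
Let $H$ be a small perturbation of a radial Hamiltonian $h$ of slope $t$,
with $H^{(p)}$ non-degenerate.
By adding small constants to $H$ near the graphs of its finitely many orbits
of period $1$ or $p$,
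we arrange that two $1$-periodic orbits of $H^{(p)}$ have the same action
only if they differ by a rotation.

For (\ref{Smith classes}) we take $a=-\infty$.
By \eqref{eq: localization},
the barcode of the Tate complex consists of two copies
of the barcode of $\CF(H;\F_p)$ dilated by $p$.
Both complexes split according to free homotopy classes,
because their differentials count cylinders.
A bar of the summand $c$ of $\CF(H;\F_p)$
starts at the action of an orbit $z$ in the class $c$.
The two corresponding Tate bars start at the action of $z^p$.
No other orbit of $H^{(p)}$ has this action,
so they belong to the summand $c^p$.
Counting infinite bars,
we see that the Tate homology in the class $c'$ has dimension
$$
2\sum_{c\,:\;c^p=c'}\dim\SH^t_c(\F_p)\,.
$$
Since $H^{(p)}$ has slope $pt$,
we conclude by applying \eqref{eq: Tate bound} to the summand $c'$.

For (\ref{Smith local}) we take $t>T(x)$.
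Choose an interval $(a,b)$ around the action of the circle corresponding to $x$,
so small that $[a,b]$ contains only one action of $h$
and $[pa,pb]$ only one action of $ph$.
If the perturbation is small enough
then the cylinders counted in these windows have small energy,
and so each of them stays near a single circle of orbits,
as in the definition of local Floer homology.
Thus the Floer complex of $H$ in the window $(a,b)$
splits according to the Reeb orbits of period $T(x)$,
and the Tate complex in the window $(pa,pb)$
splits according to those of period $pT(x)$.
As above, every infinite bar of the summand $x$
gives two infinite bars of the summand $x^p$.
The result follows from \eqref{eq: Tate bound} for this summand.
\end{proof}

\section{Visibility of iterated orbits}\label{sec: local}

Let $y$ be a simple closed orbit with return map $\varphi$,
and denote by $\HF(\varphi^j;\F)$ the local Floer homology of $\varphi^j$ at its fixed point.
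We use the following two facts,
which hold over every field $\F$ (see also \cite[Section 2]{CGG1}).
First, by McLean \cite{Mc} for the inequality and Fender \cite{Fe} for the equality,
\begin{equation}\label{eq: return map}
\dim\SH(y^j;\F)\leq 2\dim\HF(\varphi^j;\F)\,,\quad\text{with equality if } j=1\,.
\end{equation}
Second, let $M$ be the least common multiple of the orders
of the roots of unity that are eigenvalues of $d\varphi$
(and $M=1$ if there are none).
By the persistence theorem of Ginzburg and G\"urel \cite{GG1},
\begin{equation}\label{eq: persistence}
\dim\HF(\varphi^j;\F)=\dim\HF(\varphi^{\gcd(j,M)};\F)\,.
\end{equation}
In particular, for each field the sequence $\dim\SH(y^j;\F)$ is bounded.

The next proposition is an analogue of the iteration theorems
for local contact homology and invariant local Morse homology in \cite{HM, HHM}.
We give a proof that needs no equivariant transversality.

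\begin{prop}\label{prop: iterates}
Let $x$ be a visible closed orbit.
There is an integer $q_0$ such that $x^l$ is visible
for every $l\geq 1$ that has no prime factor smaller than or equal to $q_0$.
\end{prop}

\begin{proof}
Write $x=y^m$ with $y$ simple.
For $j\geq 1$, consider the $j$-fold cyclic cover of a tubular neighborhood of $y$,
with the pullback contact form.
Its core $\tilde{y}_j$ is a simple closed orbit with return map $\varphi^j$.
Let $C_j$ be a local Floer complex of $y^j$ over $\Z$.
It is $\Z$-graded, since the contact structure is trivial near $y$.
Its generators wind $j$ times around the neighborhood,
so each generator and each Floer cylinder has exactly $j$ lifts to the cover.
Pulling back the regular Floer data,
we thus obtain a local Floer complex $\widetilde{C}_j$ of $\tilde{y}_j$
that is a bounded complex of free $\Z[\Z_j]$-modules
and has $C_j$ as its complex of coinvariants.
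Set $V_j(\F)=H(\widetilde{C}_j\otimes\F)$.
Then
\begin{equation}\label{eq: invariants}
\SH(y^j;\Q)\cong V_j(\Q)^{\Z_j}\,.
\end{equation}

By \eqref{eq: return map} applied to $\tilde{y}_j$ and by \eqref{eq: persistence},
we have $\dim V_j(\F)=\dim V_{\gcd(j,M)}(\F)$ for every field $\F$.
Hence $\dim V_j(\Q)$ is bounded by a constant $D$.
Moreover, for all sufficiently large primes $q$
we have $\dim V_j(\F_q)=\dim V_j(\Q)$ for the finitely many divisors $j$ of $M$,
and therefore for all $j$.
Choose $q_0\geq\max\{m,D+1\}$ so that this holds for all primes $q>q_0$.
For such primes, none of the groups $V_j(\Z)$ has $q$-torsion.

Let $l$ have no prime factor smaller than or equal to $q_0$,
and let $q>q_0$ be a prime.
We claim that
\begin{equation}\label{eq: change of field}
\SH(x^l;\Q)=0\quad\Longrightarrow\quad\SH(x^l;\F_q)=0\,.
\end{equation}
Put $j=ml$, so that $\Z_j=\Z_m\times\Z_l$.
A non-trivial irreducible rational representation of $\Z_l$
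has dimension at least $q'-1>D$ for some prime factor $q'$ of $l$.
Thus $\Z_l$ acts trivially on $V_j(\Q)$.
If $\SH(x^l;\Q)=0$, then \eqref{eq: invariants} gives $V_j(\Q)^{\Z_m}=0$.
Let $B$ be the complex of $\Z_m$-coinvariants of $\widetilde{C}_j\otimes\Z_{(q)}$.
Since $q$ does not divide $m$,
it is a direct summand of $\widetilde{C}_j\otimes\Z_{(q)}$.
Its homology is therefore torsion free and rationally trivial, hence zero.
So $B$ is a bounded acyclic complex of free $\Z_{(q)}[\Z_l]$-modules,
and is thus contractible over this ring.
Its complex of $\Z_l$-coinvariants $C_j\otimes\Z_{(q)}$ is then also contractible,
which proves \eqref{eq: change of field}.

We conclude by induction on the number of prime factors of $l$.
Suppose that $x^l$ is visible, and let $q>q_0$ be a prime.
Then $\SH(x^l;\F_q)\neq 0$,
and so $\SH(x^{lq};\F_q)\neq 0$ by Proposition \ref{prop: Smith} (\ref{Smith local}).
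By \eqref{eq: change of field} applied to $lq$,
the orbit $x^{lq}$ is visible.
\end{proof}

\section{Infinitely many closed orbits}\label{sec: main}

In this section we prove Theorem \ref{thm: main}.
Let $x$ be a visible orbit of period $T$ in a tame class $g$,
and let $p$ and $N$ be as in \eqref{eq: tame}.
Condition \eqref{eq: tame} is preserved if we replace $N$ by a multiple.
By Proposition \ref{prop: iterates} we can thus assume
that $x^l$ is visible for all $l\equiv 1\bmod N$.
Consider the sets of classes
$$
R=\{\,g^l \mid l\geq 1,\; l\equiv 1\bmod N\,\}
\qquad\text{and}\qquad
U=\{\,g^{pi}\mid i\geq 1\,\}\,.
$$
They are disjoint by \eqref{eq: tame},
and the map $c\mapsto c^p$ sends $R\cup U$ into $U$.
For $t\notin\Spec(\alpha)$ we write
$$
d(t)=\dim\SH^t(\F_p)\,,\qquad
d_R(t)=\sum_{c\in R}\dim\SH^t_c(\F_p)\,,\qquad
d_U(t)=\sum_{c\in U}\dim\SH^t_c(\F_p)\,.
$$

Let $y_1,y_2,\ldots$ be the finite or infinite list of simple closed orbits,
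and set $T_i=T(y_i)$.
Suppose by contradiction that $\sum_i 1/T_i$ is finite.
Then $\epsilon_I=\sum_{i>I}1/T_i$ tends to zero as $I\to\infty$,
and for every $X>0$ we have
\begin{equation}\label{eq: tail}
\#\{\,(i,j)\mid i>I,\; j\geq 1,\; jT_i\leq X\,\}\leq\epsilon_I X\,.
\end{equation}
We denote the Lebesgue measure of a set $A$ by $|A|$.

\subsection*{Homology in the classes of $R$}

Let $E=\{\,t\notin\Spec(\alpha)\mid d_R(t)>0\,\}$.
We first show that there is $\kappa>0$ such that
\begin{equation}\label{eq: density}
|E\cap[X,pX]|\geq\kappa X\qquad\text{for all sufficiently large } X\,.
\end{equation}
Let $L_X$ be the set of $l\equiv 1\bmod N$ with $lT\in[X+1,pX-1]$.
Its cardinality is $\rho X+O(1)$, where $\rho=(p-1)/(NT)$.
Fix $I$ with $p\,\epsilon_I\leq\rho/8$.
Then fix a positive $\delta<\min\{1,T/2\}$
such that $\sum_{i\leq I}2\delta/T_i\leq 1/8$,
and such that $\delta$ is smaller than the positive generator of $T\Z+T_i\Z$
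for every $i\leq I$ with $T_i/T$ rational.

Call $l\in L_X$ \emph{good} if $lT$ is the only period in $[lT-\delta,lT+\delta]$.
We estimate how many $l$ fail to be good because of an iterate of some $y_i$.
\begin{itemize}
\item Each period is within $\delta$ of at most one multiple of $T$.
By \eqref{eq: tail}, the orbits with $i>I$
thus account for at most $\rho X/8$ values of $l$.
\item The orbits with $i\leq I$ and $T_i/T$ rational account for none,
by the choice of $\delta$.
\item If $i\leq I$ and $T_i/T$ is irrational
then the numbers $lT$, for $l\equiv 1\bmod N$, are equidistributed modulo $T_i$.
These orbits together account for at most $\rho X/8+o(X)$ values.
\end{itemize}
For large $X$ there are therefore at least $\rho X/2$ good values.

Let $l$ be good.
Since $\SH(x^l;\F_p)\neq 0$,
the third term of \eqref{eq: triangle} for the class $g^l$ and the period $lT$ is non-zero.
Hence one of the other two terms is non-zero,
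and so $E$ contains $(lT-\delta,lT)$ or $(lT,lT+\delta)$.
These intervals lie in $[X,pX]$ and are disjoint for different $l$.
This proves \eqref{eq: density} with $\kappa=\delta\rho/2$.

\subsection*{Accumulation in the classes of $U$}

Summing Proposition \ref{prop: Smith} (\ref{Smith classes}) over $c'\in U$,
and using that $R$ and $U$ are disjoint, we obtain
$$
d_U(pt)\geq d_U(t)+d_R(t)
$$
whenever $pt\notin\Spec(\alpha)$.
For $k\geq 1$ and $t\in[1,p]$,
let $v_k(t)$ be the number of $a\in\{0,\ldots,k-1\}$ with $p^at\in E$.
By induction,
\begin{equation}\label{eq: accumulation}
d(p^kt)\geq d_U(p^kt)\geq\sum_{a=0}^{k-1}d_R(p^at)\geq v_k(t)
\end{equation}
whenever $p^kt\notin\Spec(\alpha)$.
By \eqref{eq: density} there is a constant $a_0$ such that
$$
\int_1^p v_k(t)\,dt=\sum_{a=0}^{k-1}p^{-a}\,\big|E\cap[p^a,p^{a+1}]\big|\geq\kappa(k-a_0)\,.
$$
Let $A_k=\{\,t\in[1,p]\mid v_k(t)\geq\kappa k/(2p)\,\}$.
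Since $v_k\leq k$,
the integral is at most $k|A_k|+\kappa k/2$.
Thus for all large $k$ we have
\begin{equation}\label{eq: lower bound}
|A_k|\geq\frac{\kappa}{3}\,,\qquad\text{and}\qquad
d(p^kt)\geq\frac{\kappa k}{2p}\quad\text{for almost every } t\in A_k\,,
\end{equation}
where the second inequality follows from \eqref{eq: accumulation}.

\subsection*{An upper bound for the dimension}

Let $C$ be as in Lemma \ref{lemma: bars},
and let $s>C+1$ be outside $\Spec(\alpha)$.
Choose $s'\in[s-C-1,s-C]$ also outside $\Spec(\alpha)$.
The map $\SH^{s'}(\F_p)\to\SH^s(\F_p)$ vanishes,
so $d(s)$ is the dimension of its cokernel.
Applying \eqref{eq: triangle} at each period between $s'$ and $s$ gives
\begin{equation}\label{eq: upper bound}
d(s)\leq\sum_{T(z)\in[s-C-1,\,s]}\dim\SH(z;\F_p)\,.
\end{equation}
Fix $J$ with $(C+1)\,p\,\epsilon_J<\kappa/3$.
The local homologies of the iterates of $y_1,\ldots,y_J$ have bounded dimension,
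by \eqref{eq: return map} and \eqref{eq: persistence}.
Hence their total contribution to \eqref{eq: upper bound}
is at most a constant $D_J$, independent of $s$.

Let $B_k$ be the set of $t\in[1,p]$ such that $[p^kt-C-1,p^kt]$
contains the period of an iterate of some $y_i$ with $i>J$.
By \eqref{eq: tail},
$$
|B_k|\leq p^{-k}(C+1)\,\epsilon_J\,p^{k+1}<\frac{\kappa}{3}\,.
$$
For large $k$ the set $A_k\smallsetminus B_k$ therefore has positive measure.
At almost every point $t$ of this set,
\eqref{eq: lower bound} and \eqref{eq: upper bound} give
$$
\frac{\kappa k}{2p}\leq d(p^kt)\leq D_J\,.
$$
This is impossible for large $k$,
and Theorem \ref{thm: main} is proved.

\section{Growth of the number of simple closed orbits}\label{sec: growth}

We now prove Theorem \ref{thm: growth}.
By \eqref{eq: triangle},
there is an interval $(a,b)$ adjacent to the period of the visible orbit,
and disjoint from $\Spec(\alpha)$,
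on which $\SH^t_g(\Q)\neq 0$.
Let $C$ be as in Lemma \ref{lemma: bars},
and put $\eta=(b-a)/(C+1)$.

\begin{lemma}\label{lemma: prime classes}
Suppose that the classes $g^l$, $l\geq 1$, are pairwise distinct.
Then for every prime $q$ there are at least $\lfloor\eta q\rfloor$ simple closed orbits
having an iterate in the class $g^q$ of period smaller than $qb$.
\end{lemma}

\begin{proof}
We have $\SH^t_g(\F_q)\neq 0$ for $t\in(a,b)$.
By Proposition \ref{prop: Smith} (\ref{Smith classes}),
$\SH^s_{g^q}(\F_q)\neq 0$ for all $s\in(qa,qb)\smallsetminus\Spec(\alpha)$.
Every open subinterval of $(qa,qb)$ of length $C+1$
then contains the period of an orbit in the class $g^q$.
Otherwise, by Lemma \ref{lemma: bars},
a continuation map between two of these non-zero groups
would be both zero and an isomorphism.
This gives $\lfloor\eta q\rfloor$ orbits in the class $g^q$ with distinct periods.

Their underlying simple orbits are distinct.
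Indeed, if $y^j$ and $y^{j'}$ both belong to $g^q$
then $y^{jj'}$ belongs to $g^{qj'}$ and to $g^{qj}$, and so $j=j'$.
\end{proof}

For large $T$ there is a prime $q$ in $[T/(2b),T/b]$,
so Lemma \ref{lemma: prime classes} implies the first statement of Theorem \ref{thm: growth}.

For the second statement, choose $\beta\in H^1(W;\Z)$ with $\beta(g)=e>0$.
The classes $g^l$ are then pairwise distinct.
Let $q>e$ be a prime,
and let $y$ be one of the simple orbits given by the lemma,
with $y^j$ in the class $g^q$.
Then $j\,\beta(y)=qe$.
If $q$ divides $j$ then $T(y)<b$,
which happens for at most $\NN(b)$ orbits.
For all the others $j$ divides $e$,
and $q$ is the largest prime factor of $\beta(y)$.
Different primes thus give different orbits of this second kind, and so
$$
\NN(T)\geq\sum_{\substack{e<q\leq T/b\\ q\text{ prime}}}
\big(\lfloor\eta q\rfloor-\NN(b)\big)\,.
$$
By the prime number theorem,
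the right hand side is asymptotic to a positive multiple of $T^2/\log T$.

\section{Uniform perturbations of the contact form}\label{sec: C0}

In this section we prove Corollary \ref{cor: open dense}.
Each form $f\alpha$ is induced on the boundary of a Liouville domain in $\widehat{W}$,
whose symplectic homology is that of $W$ and hence vanishes.
We denote the corresponding filtered groups by $\SH^t_c(f;\F)$.
They are defined whether or not $f\alpha$ is locally finite.

Fix a tame class $g$ represented by a loop in $\partial W$.
Let $\mathcal{U}$ be the set of $f$ for which the continuation map
$\SH^a_g(f;\Q)\to\SH^b_g(f;\Q)$ is non-zero
for some $a<b$ outside $\Spec(f\alpha)$.
For $f\in\mathcal{U}$, the form $f\alpha$ has infinitely many simple closed orbits.
This is clear if it is not locally finite.
If it is locally finite then, since $\SH^t_g(f;\Q)=0$ for small $t$,
\eqref{eq: triangle} provides a visible orbit in the class $g$,
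and Theorem \ref{thm: main} applies.
It remains to prove the following.

\begin{prop}
The set $\mathcal{U}$ is open and dense for the $\mathcal{C}^0$-topology.
\end{prop}

\begin{proof}
We use the stability of filtered symplectic homology
under changes of the contact form (see for instance \cite{StZ}).
If $|\log(f'/f)|\leq\epsilon$ and $e^{\epsilon}a<a'<b'<e^{-\epsilon}b$,
with $a'$ and $b'$ outside $\Spec(f'\alpha)$,
then the continuation map for $f$ factors as
$$
\SH^a_g(f;\Q)\longrightarrow\SH^{a'}_g(f';\Q)\longrightarrow
\SH^{b'}_g(f';\Q)\longrightarrow\SH^b_g(f;\Q)\,.
$$
Such $a'$ and $b'$ exist as soon as $e^{2\epsilon}<b/a$,
because the spectrum is nowhere dense.
Thus $\mathcal{U}$ is open.

For density we may start from $f=1$, since $\alpha$ is arbitrary.
Represent $g$ by an embedded loop $\gamma$ in $\partial W$
positively transverse to the contact structure,
for instance the transverse push-off of an isotropic approximation of the given loop.
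Parametrize it so that $\alpha(\dot\gamma)=1$.
The covector $\iota_{\dot\gamma}d\alpha$ vanishes on $\dot\gamma$.
So there are functions $f$, arbitrarily $\mathcal{C}^0$-close to $1$,
with $f=1$ and $df=\iota_{\dot\gamma}d\alpha$ along $\gamma$.
For such a function
$$
\iota_{\dot\gamma}\,d(f\alpha)=-df+\iota_{\dot\gamma}d\alpha=0\,,
$$
hence $\gamma$ is a simple closed Reeb orbit of $f\alpha$.
We make it non-degenerate by a small change of the second derivatives of $f$ along $\gamma$.
After a further $\mathcal{C}^{\infty}$-small perturbation
the whole form is non-degenerate, hence locally finite,
and it still has a simple closed orbit in the class $g$.
This orbit is visible.
By \eqref{eq: triangle},
$\SH^t_g(f;\Q)$ is then non-zero on an interval that contains no period.
The continuation maps within this interval are isomorphisms,
and so $f\in\mathcal{U}$.
\end{proof}

\begin{thebibliography}{99}

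\bibitem{Ci} K. Cieliebak,
\emph{Handle attaching in symplectic homology and the chord conjecture},
J. Eur. Math. Soc. \textbf{4} (2002).

\bibitem{CGG1} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel,
\emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures},
arXiv:2410.13093.

\bibitem{CGG2} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel,
\emph{On the Hofer--Zehnder conjecture for Reeb flows without symmetry},
arXiv:2611.17542.

\bibitem{CGGM} E. \c{C}ineli, V. L. Ginzburg, B. Z. G\"urel and M. Mazzucchelli,
\emph{Invariant sets and hyperbolic closed Reeb orbits},
arXiv:2309.04576.

\bibitem{CGHHL} D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings and H. Liu,
\emph{Proof of Hofer--Wysocki--Zehnder's two or infinity conjecture},
arXiv:2310.07636.

\bibitem{Fe} E. Fender,
\emph{Local symplectic homology of Reeb orbits},
arXiv:2010.01438.

\bibitem{FP} R. Fernandes and J. Pering,
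\emph{On the growth rate of Reeb orbits on star-shaped hypersurfaces},
arXiv:2605.12463.

\bibitem{Fr} J. Franks,
\emph{Geodesics on $S^2$ and periodic points of annulus homeomorphisms},
Invent. Math. \textbf{108} (1992).

\bibitem{GG1} V. L. Ginzburg and B. Z. G\"urel,
\emph{Local Floer homology and the action gap},
J. Symplectic Geom. \textbf{8} (2010).

\bibitem{GG2} V. L. Ginzburg and B. Z. G\"urel,
\emph{Non-contractible periodic orbits in Hamiltonian dynamics on closed symplectic manifolds},
Compos. Math. \textbf{152} (2016).

\bibitem{GS} V. L. Ginzburg and J. Shon,
\emph{On the filtered symplectic homology of prequantization bundles},
Internat. J. Math. \textbf{29} (2018).

\bibitem{Gu} B. Z. G\"urel,
\emph{On non-contractible periodic orbits of Hamiltonian diffeomorphisms},
Bull. Lond. Math. Soc. \textbf{45} (2013).

\bibitem{HHM} D. Hein, U. Hryniewicz and L. Macarini,
\emph{Transversality for local Morse homology with symmetries and applications},
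Math. Z. \textbf{293} (2019).

\bibitem{HZ} H. Hofer and E. Zehnder,
\emph{Symplectic invariants and Hamiltonian dynamics},
Birkh\"auser, 1994.

\bibitem{HM} U. Hryniewicz and L. Macarini,
\emph{Local contact homology and applications},
J. Topol. Anal. \textbf{7} (2015).

\bibitem{Mc} M. McLean,
\emph{Local Floer homology and infinitely many simple Reeb orbits},
Algebr. Geom. Topol. \textbf{12} (2012).

\bibitem{MS} E. Murphy and K. Siegel,
\emph{Subflexible symplectic manifolds},
Geom. Topol. \textbf{22} (2018).

\bibitem{Oa} A. Oancea,
\emph{The K\"unneth formula in Floer homology for manifolds with restricted contact type boundary},
Math. Ann. \textbf{334} (2006).

\bibitem{Ri} A. F. Ritter,
\emph{Topological quantum field theory structure on symplectic cohomology},
J. Topol. \textbf{6} (2013).

\bibitem{Se} P. Seidel,
\emph{The equivariant pair-of-pants product in fixed point Floer cohomology},
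Geom. Funct. Anal. \textbf{25} (2015).

\bibitem{Sh} E. Shelukhin,
\emph{On the Hofer--Zehnder conjecture},
Ann. of Math. \textbf{195} (2022).

\bibitem{SZ} E. Shelukhin and J. Zhao,
\emph{The $\mathbb{Z}/(p)$-equivariant product-isomorphism in fixed point Floer cohomology},
J. Symplectic Geom. \textbf{19} (2021).

\bibitem{StZ} V. Stojisavljevi\'c and J. Zhang,
\emph{Persistence modules, symplectic Banach--Mazur distance and Riemannian metrics},
Internat. J. Math. \textbf{32} (2021).

\bibitem{Su} Y. Sugimoto,
\emph{On the Hofer--Zehnder conjecture for non-contractible periodic orbits in Hamiltonian dynamics},
arXiv:2102.05273.

\bibitem{Zi} W. Ziller,
\emph{Geometry of the Katok examples},
Ergodic Theory Dynam. Systems \textbf{3} (1983).

\end{thebibliography}

\end{document}
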